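\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title[Trains of lattice solitary waves]{Stability of trains of lattice
solitary waves of arbitrary amplitude in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider FPU lattices with a strictly convex potential and diverging trains
of supersonic solitary waves, which may have any size and travel in either
direction. A well separated train is shown to be orbitally and asymptotically
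stable in the energy space if the energy of each wave is a strictly increasing
function of its speed. The derivative of the energy is allowed to vanish, and
for analytic potentials the condition is also necessary. No spectral
hypothesis is made.

We verify the condition for every supersonic solitary wave of the cubic FPU
lattice, and for the variational waves of Friesecke and Wattis.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the long time behavior of solitary waves in the
Fermi--Pasta--Ulam (FPU) lattice
$$\ddot q_n=V'(q_{n+1}-q_n)-V'(q_n-q_{n-1}),\qquad n\in\Z.$$
We assume that on an open interval $I\ni0$,
\begin{equation}
V\in C^4(I),\quad V''>0,\quad V(0)=V'(0)=0,\quad V''(0)=1. \tag{V}
\end{equation}
The last condition only normalizes the speed of sound. Put $u_{2n}=-\dot q_n$
and $u_{2n+1}=q_{n+1}-q_n$, and let $h_j(r)=r^2/2$ for even $j$ and $h_j=V$
for odd $j$. The lattice becomes
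\begin{equation}\label{eq:FPU}
\dot u=JH'(u),\qquad H(u)=\sum_{j\in\Z}h_j(u_j),\qquad (Ju)_j=u_{j-1}-u_{j+1},
\end{equation}
and its energy space is $l^2=l^2(\Z)$.

Let $Af(x)=\int_{x-1/2}^{x+1/2}f$. By a \emph{solitary wave} of velocity $c$,
$|c|>1$, we mean a nonzero continuous solution of
\begin{equation}\label{eq:wave}
cR=AP,\qquad cP=AV'(R)
\end{equation}
such that $R:\R\to I$ tends to $0$ at $\pm\infty$ and does not change sign.
Let $U_c[y]$ be the sequence equal to $P(j/2-y)$ for even $j$ and to
$R(j/2-y)$ for odd $j$. Then $u_c(t)=U_c[ct]$ solves \eqref{eq:FPU}. By
Lemma \ref{lem:wave} below, every solitary wave is even after a translation
and lies on a locally unique $C^2$-branch parametrized by $c$. We write $E$
for the energy $H(u_c)$ along this branch, as a function of the speed $|c|$.

Friesecke and Pego \cite{FP} reduced the stability of a wave with $E'\ne0$
under exponentially localized perturbations to a decay estimate for the
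linearized equation, and proved that estimate for small waves. Mizumachi and
Pego \cite{MP} proved it for Toda solitons. In these two cases Mizumachi
\cite{M1} obtained orbital and asymptotic stability in $l^2$, by an argument
that applies whenever $E'\neq0$ and the linear estimate is known. Herrmann and
Matthies \cite{HM} verified the estimate for very fast waves in singular
potentials, and pointed out that the problem was open at moderate speeds.
Stability of several waves was proved for two small counterpropagating waves
by Hoffman and Wayne \cite{HW}, for $N$ small waves moving in one direction by
Mizumachi \cite{M2}, and for Toda multi-solitons by Benes, Hoffman and Wayne
\cite{BHW}. It is also known that a change of sign of $E'$ produces a change
of spectral stability (\cite{FP,CKVX}).

We treat any number of waves of any size, under the sole condition
\begin{itemize}
\item[(E)] $E$ is strictly increasing near the speed of the wave.
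\end{itemize}

\begin{theorem}\label{thm:1}
Suppose {\rm(V)}. Let $u_{c_1},\dots,u_{c_N}$ be solitary waves satisfying
{\rm(E)}, with $c_1<\dots<c_N$, and let $1<\sigma<\min|c_i|$. Given
$\varepsilon>0$, there is $\delta>0$ with the following property. If
$$y_{i+1}-y_i\ge1/\delta\quad(1\le i<N),\qquad
\Bigl\|u(0)-\sum_iU_{c_i}[y_i]\Bigr\|_{l^2}\le\delta,$$
then the solution of \eqref{eq:FPU} exists for all $t\ge0$, and there are
numbers $c_i^+$ and $C^1$-functions $x_i(t)$ such that
\begin{align}
&\Bigl\|u(t)-\sum_iU_{c_i}[x_i(t)]\Bigr\|_{l^2}+\sum_i|\dot x_i(t)-c_i|
\le\varepsilon\quad\text{for $t\ge0$},\label{eq:orb}\\
&\lim_{t\to\infty}\Bigl\|u(t)-\sum_iU_{c_i^+}[x_i(t)]
\Bigr\|_{l^2(|j|/2\ge\sigma t)}=0,\qquad
\lim_{t\to\infty}\dot x_i(t)=c_i^+.\label{eq:asym}
\end{align}
If $E'>0$ for each wave, the left hand side of \eqref{eq:orb} is $O(\delta)$.
\end{theorem}

The condition (E) is sharp, also at critical points of $E$.

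\begin{theorem}\label{thm:2}
Suppose {\rm(V)}. Let $u_c$ be a solitary wave such that $E$ is nonincreasing
on some interval with endpoint $|c|$. Then there are $\varepsilon_0>0$ and
solutions with $u(0)$ arbitrarily close to $U_c[0]$ in $l^2$ such that
$\inf_y\|u(t)-U_c[y]\|_{l^2}\ge\varepsilon_0$ for some $t>0$.
\end{theorem}

\begin{remark}
If $V$ is real analytic, then so is $E$ by the analytic implicit function
theorem, and exactly one of the two theorems applies to each wave. Thus
\emph{a solitary wave is orbitally stable if and only if {\rm(E)} holds}. This
is the counterpart of the convexity criterion of Grillakis, Shatah and Strauss
\cite{GSS}, whose theory needs a conserved quantity that the lattice lacks.
For instability at a critical speed in generalized KdV equations, see
\cite{CCP}.
\end{remark}

It remains to decide whether (E) holds, although the profiles are not
explicit. Our third result does this at all speeds for the cubic lattice of
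Fermi, Pasta and Ulam.

\begin{theorem}\label{thm:3}
A solitary wave satisfies $E'>0$ in each of the following cases.
\begin{itemize}
\item[(i)] $V(r)=\frac12r^2+\frac\alpha3r^3+\frac\beta4r^4$ with
$\alpha\ne0$ and $0\le\beta\le\frac23\alpha^2$, and $\alpha R\ge0$.
\item[(ii)] {\rm(V)} holds, and $W=P/c$ is a local minimizer of $\int W^2dx$
among the functions in $L^2(\R)$ with the same value of $\int V(AW)dx$. Here
$V$ may be replaced by a $C^2$-function that agrees with it on the range
of $R$.
\end{itemize}
\end{theorem}

\begin{remark}
If $\beta=0$, every bounded solution of \eqref{eq:wave} satisfies
$\alpha R=\sum_{n\ge1}(A/c)^{2n}(\alpha R)^2\ge0$, and solitary waves exist
for all $|c|>1$ (\cite{SW}). Hence \emph{all supersonic solitary waves of the
cubic FPU lattice, and all well separated diverging trains of them, are
asymptotically stable in $l^2$}. Case (ii) is the variational problem by which
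Friesecke and Wattis \cite{FW} constructed waves of arbitrarily large energy
for superquadratic potentials. So their waves are stable whenever (V) holds on
an interval containing their range. We do not determine the sign of $E'$ at
every speed for other potentials, such as the purely quartic one.
\end{remark}

The proofs have three ingredients. The first is linear. We remove the neutral
modes by a transformation of Moutard type. It was suggested by the division by
the soliton in Martel and Merle \cite{MM}, and for the Toda lattice it leads
to the free equation, as does the B\"acklund transformation of \cite{MP}. If
$E'\ge0$, the new equation has a positive traveling solution, and we show that
this forces its Floquet multipliers to be real. To this end we approximate the
period map by products of shears, which obey a form of the star--triangle
relation of Lam and Pylyavskyy \cite{LP}, and triangularize these products by
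an iteration modeled on the qd algorithm of Rutishauser \cite{Ru}.

The second ingredient replaces the splitting of the solution in \cite{M1,M2}.
We cut off the perturbation at a fixed distance in front of each wave, and
bound the error by the energy which crosses that point. This uses the virial
estimate of \cite{M1}, in the spirit of \cite{MMT}. No linear theory for
several waves is needed.

The third ingredient, which gives Theorem \ref{thm:3} (i), is an inequality
for the moments of $R$ at a critical point of $E$. It comes from the same
positive solution.

Section \ref{sec:2} collects properties of the profiles, and Section
\ref{sec:3} contains the linear theory. The three theorems are proved in
Sections \ref{sec:4}, \ref{sec:5} and \ref{sec:6}.

We use the notation $\la u,v\ra=\sum u_jv_j$, $(Su)_j=u_{j+2}$ and
$f^-=\max(-f,0)$. The spaces $l^2_a$ and $L^2_a$ carry the norms
$\|u\|_a=(\sum e^{aj}|u_j|^2)^{1/2}$ and $\|e^{ax}f\|_{L^2}$. The letters $C$
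and $\theta$ stand for large and small positive constants, and $f\lesssim g$
means $f\le Cg$.

\section{Preliminaries}\label{sec:2}
The maps $u_j\mapsto(-1)^{j+1}u_{-j}$ and $(u,V)\mapsto(-u,V(-\,\cdot))$
preserve \eqref{eq:FPU}. When dealing with one wave we may therefore assume
$c>1$ and $R\ge0$. Then $R>0$, since its zero set is open by \eqref{eq:wave}.
Define $\kappa=\kappa(c)>0$ by $\sinh\kappa=c\kappa$, so that
$Ae^{\pm2\kappa x}=ce^{\pm2\kappa x}$.

Consider an operator
$$K=c^{-2}Ak_0Ak_1,$$
where $k_0,k_1$ are positive continuous functions tending to $1$ at
$\pm\infty$. Let $K\xi=\nu\xi$ with $\xi$ bounded and $\nu\ge1$. On a distant
half line $K$ is a positive strict contraction of $L^\infty$, so comparison
with exponentials gives, for $a>0$,
\begin{equation}\label{eq:comp}
\begin{aligned}
|\xi|&\lesssim e^{-a|x|}&&\text{if }2\sinh(a/2)<ac\sqrt\nu,\\
\xi&\gtrsim e^{-a|x|}&&\text{if }2\sinh(a/2)>ac\sqrt\nu\text{ and }\xi>0.
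\end{aligned}
\end{equation}
On $L^2(k_1dx)$ the operator $K$ is self-adjoint and nonnegative, with
essential spectrum $[0,c^{-2}]$. Let $\nu_1\ge\nu_2$ be its two largest
max-min values. The next lemma uses the classical method of compound kernels
(see \cite{Ka}).

\begin{lemma}\label{lem:sturm}
Let $k_0,k_1$ be even, and suppose that $K\Xi=\Xi$ for a continuous odd
function $\Xi$ which is positive on $(0,\infty)$.
\begin{itemize}
\item[(i)] We have $\nu_2\le1$. If $\nu_2=1$, then $\nu_1>1$ and both are
simple eigenvalues.
\item[(ii)] If $\Psi$ is continuous, $K\Psi=\Psi$ and
$e^{-2\kappa|x|}\lesssim\Psi(x)\lesssim e^{-2\kappa x}$ for large $|x|$, then
$\Psi>0$ on $\R$.
\end{itemize}
\end{lemma}
\begin{proof}
With respect to $k_1dx$, the kernel of $K$ is
$$K(x,y)=c^{-2}\int1_{|x-s|\le1/2}\,1_{|y-s|\le1/2}\,k_0(s)\,ds.$$
The exterior square $K^{[2]}$ acts on functions on $\{x_1<x_2\}$ with kernel
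$\det(K(x_i,y_j))$, and $\|K^{[2]}\|\le\nu_1\nu_2$. The $2\times2$ minors of
$1_{|x-s|\le1/2}$ are nonnegative, so this kernel is nonnegative by the
Cauchy--Binet formula. It is continuous, and positive on the diagonal by the
Schwarz inequality. Thus the Perron--Frobenius theorem applies to $T=K$ and to
$T=K^{[2]}$. If $\|T\|$ is an eigenvalue, it is simple and has a positive
eigenfunction. If $0\le\xi\in L^2$ and $T\xi\ge\|T\|\xi$, then $\xi=0$ or
$\xi>0$.

Suppose $\nu_2\ge1$, and let $\chi_1>0$ and $\chi_2$ be orthogonal
eigenfunctions for $\nu_1$ and $\nu_2$. Then $\nu_1>\nu_2$, and
$\chi_1\wedge\chi_2$ is the top eigenfunction of $K^{[2]}$. Hence $\nu_2$ is
simple and $\chi_2/\chi_1$ is strictly monotone. As $\chi_1$ is even, $\chi_2$
must be odd. On odd functions $K$ has the kernel $K(x,y)-K(x,-y)\ge0$,
$x,y>0$, and the Schur test with $\Xi$ shows that its norm there is at most
$1$. This proves (i).

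For (ii), assume first that $\nu_1>1$. By \eqref{eq:comp},
$\chi_1\lesssim e^{-a|x|}$ with some $a>2\kappa$. The function
$W=\Psi(x_1)\chi_1(x_2)-\chi_1(x_1)\Psi(x_2)$ satisfies $K^{[2]}W=\nu_1W$
pointwise, so $K^{[2]}W^-\ge\nu_1W^-$. Moreover
$$W^-\le\Psi^-(x_1)\chi_1(x_2)+\chi_1(x_1)|\Psi(x_2)|\in L^2(x_1<x_2).$$
Since $\|K^{[2]}\|\le\nu_1$, we find that $W$ has one sign. So $\Psi/\chi_1$
is monotone, although it tends to $+\infty$ at both ends. This contradiction
shows that $\|K\|\le1$. Now $\Psi^-$ has compact support and
$K\Psi^-\ge\Psi^-$, whence $\Psi^-=0$. Finally, the zero set of $\Psi=K\Psi$
is open, hence empty.
\end{proof}

\begin{lemma}\label{lem:wave}
Let $(R,P)$ be a solitary wave with $c>1$ and $R>0$.
\begin{itemize}
\item[(i)] After a translation, $R$ and $P$ are even and have negative
derivatives on $(0,\infty)$.
\item[(ii)] On $L^2_a$, $0\le a<2\kappa$, the eigenvalues of
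$K=c^{-2}A^2V''(R)$ in $[1,\infty)$ are $\nu_1>1$ and $1$. Both are
algebraically simple, and $KR'=R'$.
\item[(iii)] The even solutions of $c^2R=A^2V'(R)$ which vanish at infinity and
are close to $(c,R)$ in $\R\times L^\infty$ form a curve of solitary waves
parametrized by $c$. It is $C^2$ for the norm $\sup e^{3\kappa|x|/2}|R(x)|$.
\item[(iv)] There are $\varrho(c)>0$ and $\epsilon>0$ such that both $R$ and
$P$ are $\varrho(c)e^{-2\kappa(c)|x|}+O(e^{-(2\kappa+\epsilon)|x|})$. This
expansion may be differentiated once in $c$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We use moving planes. Let $\Delta(x)=\max(1-|x|,0)$ be the kernel of $A^2$
and $d_\lambda(x)=R(\lambda-x)-R(\lambda+x)$ for $x>0$. Then
$$c^2d_\lambda(x)=\int_0^\infty\{\Delta(x-y)-\Delta(x+y)\}
q_\lambda(y)d_\lambda(y)\,dy,$$
where $q_\lambda(y)$ is a value of $V''$ between $R(\lambda\pm y)$. The kernel
is nonnegative, and positive for $|x-y|<1$. Fix $L$ so large that
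$q_\lambda(y)\le c$ whenever $d_\lambda(y)<0$ and $\lambda+y\ge L$. Then
$$c^2\|d_\lambda^-\|_\infty\le
\bigl(c+C|\{0<y<L-\lambda:d_\lambda(y)<0\}|\bigr)\|d_\lambda^-\|_\infty.$$
So $d_\lambda\ge0$ if $\lambda\ge L$, and also if $\lambda$ is close to a
point $\lambda'$ with $d_{\lambda'}>0$. Let $[\lambda_0,\infty)$ be the
largest half line on which $d_\lambda\ge0$; here $\lambda_0>-\infty$ because
$R(-\infty)=0$. Then $d_{\lambda_0}$ has a zero, and so vanishes identically.
Taking $\lambda_0=0$, we see that $R$ is even and $R'\le0$ on $(0,\infty)$.
The inequality is strict because $R'$ solves the same integral equation with
$q=V''(R)$. The assertion on $P$ follows from \eqref{eq:wave}.

(ii) By \eqref{eq:comp} with $k_0=1$ and $k_1=V'(R)/R$, the functions $R$, $P$
and $R'$ are $O(e^{-a|x|})$ for all $a<2\kappa$. Since the eigenfunction $R'$
changes sign, $\nu_2\ge1$. Lemma \ref{lem:sturm} with $\Xi=-R'$ gives the
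claim for $a=0$. For $\nu\ge1$, the operator $\nu c^2-A^2$ is inverted on
$L^2$ and on $L^2_a$ by the same Neumann series, and $V''(R)-1$ maps both
spaces into their intersection. Hence the generalized eigenspaces in the two
spaces coincide.

(iii) On even continuous functions vanishing at infinity, with the uniform or
the weighted norm, $c^2-A^2V''(R)$ is a compact perturbation of the invertible
operator $c^2-A^2$. It is injective by \eqref{eq:comp} and (ii), so the
implicit function theorem applies in both spaces. For a nearby solution, $R^-$
is small, so $c^2R^-\le cA^2R^-$ and $R^-=0$.

(iv) Put $f=V'(R)-R$. Then $\hat R=\hat\Delta\hat f/(c^2-\hat\Delta)$, and
$f,\pd_cf=O(e^{-3\kappa|x|})$. We have $\hat\Delta(\xi)=O(|\xi|^{-2})$ in
horizontal strips, and $|\hat\Delta(\xi)|<\hat\Delta(i\operatorname{Im}\xi)$
if $\operatorname{Re}\xi\ne0$. So for small $\epsilon$ the only zeros of
$c^2-\hat\Delta$ in $|\operatorname{Im}\xi|\le2\kappa+\epsilon$ are the simple
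zeros $\pm2i\kappa$. Shifting the contour in the Fourier inversion formula
gives the expansion of $R$, and \eqref{eq:wave} gives that of $P$. The lower
bound in \eqref{eq:comp} shows $\varrho>0$.
\end{proof}

Averaging $H(u_c(t))$ in $t$, we get $E=\int(P^2/2+V(R))dx$. By
\eqref{eq:wave}, we have $\int P^2=\int RV'(R)$ and
$c\int P\pd_cP=\int V'(R)(R+c\pd_cR)$. Therefore
\begin{equation}\label{eq:dE}
cE'(c)=\int V'(R)(R+2c\pd_cR)\,dx=c^2\frac d{dc}\Bigl(\frac1c\int P^2dx\Bigr).
\end{equation}

\section{The linearized equation}\label{sec:3}
Fix a wave as in Lemma \ref{lem:wave} and $a\in(0,2\kappa)$. Put
$\phi_j=h_j'(u_{c,j})>0$ and $k_j=h_j''(u_{c,j})>0$, so that
$\dot\phi=kJ\phi$. The linearized equation is
\begin{equation}\label{eq:lin}
\dot v=Jkv.
\end{equation}
Its \emph{period map} is $M:v(0)\mapsto Sv(1/c)$. On $l^2_a$ we have
$\|S\|=e^{-a}$, and the symmetric part of $J$ has norm $2\sinh(a/2)$. Since
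$k-1$ is compact, $M$ is a compact perturbation of $Se^{J/c}$, whose norm is
at most $\rho_0=e^{-a+2\sinh(a/2)/c}<1$.

We call $v$ \emph{traveling} if $v_{j+2}(t+1/c)=v_j(t)$. Then $v_j$ is a
function of $x=j/2-ct$ and of the parity of $j$, and we denote the two
profiles by $v_0(x)$ and $v_1(x)$. A traveling $v$ solves \eqref{eq:lin} if
and only if
\begin{equation}\label{eq:trav}
cv_0-A(k_1v_1)\quad\text{and}\quad cv_1-A(k_0v_0)\quad\text{are constant.}
\end{equation}
For profiles in $L^2_a$ the constants vanish, so $\ker(M-1)$ is spanned by
$\dot u_c$ by Lemma \ref{lem:wave} (ii). Here and below, sequences on which
$M$ acts are evaluated at $t=0$. Differentiating $Su_c(1/c)=u_c(0)$ and using
$J^*=-J$, we find
\begin{equation}\label{eq:neutral}
\begin{gathered}
M\pd_cu_c=\pd_cu_c+c^{-2}\dot u_c,\qquad \la\phi,Mv\ra=\la\phi,v\ra,\\
\la\phi,\dot u_c\ra=0,\qquad\la\phi,\pd_cu_c\ra=E'(c).
\end{gathered}
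\end{equation}
Let $\cN=\operatorname{span}\{\dot u_c,\pd_cu_c\}$ and
$Z=\{z\in l^2_a:\la z,\dot u_c\ra=\la z,\pd_cu_c\ra=0\}$. Define
$\hat M:Z\to Z$ and a linear form $\ell$ on $Z$ by
$$Mz=\hat Mz+\ell(z)\pd_cu_c\pmod{\dot u_c}.$$

\begin{proposition}\label{prop:lin}
{\rm(i)} If $E'(c)>0$, the spectral radius of $\hat M$ is less than $1$.

{\rm(ii)} If $E'(c)<0$, then $\hat M$ has a real eigenvalue larger than $1$.

{\rm(iii)} If $E'(c)=0$, then $\hat M$ preserves
$Z_0=\{z\in Z:\la\phi,z\ra=0\}$ and has spectral radius less than $1$ there.
There is $z_*\in Z$ with $\hat Mz_*=z_*$ and $\la\phi,z_*\ra=1$. The number
$\ell_*=\ell(z_*)$ is nonzero, and it is positive unless $E$ is constant near
$c$.
\end{proposition}

Part (i) is the linear stability hypothesis of \cite{FP,M1}. We begin with a
finite dimensional statement. Let $G_j(s)$ be the linear map which replaces
$w_j$ by $w_j+s(w_{j-1}-w_{j+1})$ and leaves the other entries of a sequence
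$w$ unchanged. A \emph{word} is a product
$X=G_{j_n}(s_n)\cdots G_{j_1}(s_1)$ with positive weights $s_i$. Two letters
$i<i'$ are \emph{linked}, written $i\sim i'$ and $i'\sim i$, if
$j_{i'}=j_i+1$. The word is \emph{subcritical} if the matrix
$(s_i1_{i\sim i'})$ has spectral radius less than $1$, or equivalently if
\begin{equation}\label{eq:mass}
\mu_i=s_i\Bigl(1+\sum_{i'\sim i}\mu_{i'}\Bigr)
\end{equation}
has a positive solution. We call $\sum\mu_i$ the \emph{mass} of the word. Let
$\cW_m$ be the space of all sequences with $w_j=0$ for $j\ge m$.

\begin{lemma}\label{lem:word}
Let $X$ be a subcritical word with $1\le j_i\le m-1$ for all $i$. Then the
eigenvalues of $SX$ on $\cW_m/\cW_0$ lie in $[0,1]$.
\end{lemma}
\begin{proof}
We first list three moves which preserve subcriticality and mass. One may
exchange consecutive letters whose sites differ by at least $2$; these
commute. One may replace a leftmost letter $G_{j+2}(s)$ by a rightmost letter
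$G_j(s)$; note that $SG_{j+2}=G_jS$. Neither move changes the links. The third
move is the replacement of the left hand side by the right hand side in
\begin{equation}\label{eq:braid}
G_j(z)G_{j+1}(y)G_j(x)=G_{j+1}(xy/d)\,G_j(d)\,G_{j+1}(yz/d),
\end{equation}
where $d=x+z-xyz$. Both sides add $d(Jw)_j-yz(Jw)_{j+1}$ to $w_j$ and
$xy(Jw)_j+y(Jw)_{j+1}$ to $w_{j+1}$, which proves the identity. The letters
with weights $x,y$ are linked, so $xy<1$ by \eqref{eq:mass}, and $d>0$. The
links of the three letters to the rest of the word depend only on their sites.
Let $f$ and $g$ be $1$ plus the contribution of the rest to \eqref{eq:mass} at
the sites $j$ and $j+1$. Solving the three equations on either side of
\eqref{eq:braid}, we get positive masses, whose totals at these two sites are
in both cases
$$\frac{df+xyg}{1-xy}\quad\text{and}\quad\frac{xyf+yg}{1-xy}.$$
So the other equations in \eqref{eq:mass} and the mass are unchanged.

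Now put
$$T=S\,G_2(q_1)\cdots G_{m+1}(q_m)\,G_1(p_1)\cdots G_m(p_m).$$
If $p_j,q_j>0$ are small, the word $S^{-1}TX$ is subcritical. By continuity it
suffices to prove the claim for $TX$. The map $T$ preserves
$\cW_0,\dots,\cW_m$. It is thus triangular on $\cW_m/\cW_0$, and its diagonal
entries are $\zeta_j=p_jq_j$.

Write $X=G_j(x)X_1$. We move $G_j(x)$ to the left by commutations and two
applications of \eqref{eq:braid}. This gives $TG_j(x)=G_j(x'')T'$ with
$x''>0$, where $T'$ differs from $T$ only in the weights
\begin{gather*}
p_j'=p_j+x(1-p_jp_{j+1}),\qquad
q_j'=q_j+\frac{xp_{j+1}}{p_j'}(1-q_jq_{j+1}),\\
p_{j+1}'=p_jp_{j+1}/p_j',\qquad q_{j+1}'=q_jq_{j+1}/q_j'.
\end{gather*}
Hence $TX$ is similar to $T'X'$ on $\cW_m/\cW_0$, where $X'=X_1G_j(x'')$. The
word $S^{-1}T'X'$ is subcritical, has the same mass $\mu$ as $S^{-1}TX$, and
\begin{equation}\label{eq:qd}
\zeta_j'=\zeta_j+xq_j(1-\zeta_{j+1})+xp_{j+1}(1-\zeta_j),\qquad
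\zeta_j'\zeta_{j+1}'=\zeta_j\zeta_{j+1}.
\end{equation}

Repeat this step indefinitely. All weights are at most $\mu$. The letters with
weights $p_j$ and $q_j$ are linked, so \eqref{eq:mass} gives
$1-\zeta_j\ge p_j/\mu$. As $\prod\zeta_j$ is constant, the numbers $\zeta_j$,
$p_j$, $q_j$ and $1-\zeta_j$ stay bounded away from $0$. By \eqref{eq:qd},
each step multiplies $\prod\zeta_j^{m-j}\le1$ by at least $1+\theta x$. So the
weight $x$ of the moved letter tends to $0$. Every letter of $X$ is moved once
in $n$ steps and keeps its weight in between, hence $X$ tends to the identity.
A subsequence of the similar matrices $TX$ thus converges to a triangular
matrix with diagonal entries in $(0,1)$.
\end{proof}

Next we remove the neutral modes. For $v\in l^2_a$, put
$$e_j=\sum_{i\ge j}\phi_iv_i,\qquad
(\cB v)_j=\frac{e_j}{\phi_{j-1}}-\frac{e_{j+1}}{\phi_{j+1}},\qquad
\tilde k_j=k_j\frac{\phi_{j-1}\phi_{j+1}}{\phi_j^2}.$$
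The sequence $\tilde k$ is traveling. By Lemma \ref{lem:wave}, its profiles
are even and positive and tend to $1$ at infinity.

\begin{lemma}\label{lem:moutard}
The map $\cB$ is bounded from $\{v\in l^2_a:\la\phi,v\ra=0\}$ to $l^2_a$, and
its kernel is spanned by $\dot u_c$. It takes solutions of \eqref{eq:lin} to
solutions of
\begin{equation}\label{eq:tlin}
\dot\psi=J\tilde k\psi.
\end{equation}
The solution $\Psi=\cB\pd_cu_c$ is traveling, and
$c\Psi_j=A(\tilde k_{j+1}\Psi_{j+1})$. If $E'(c)\ge0$, then $\Psi>0$. If
$E'(c)=0$, then also $\Psi_j(x)\lesssim e^{-2\kappa|x|}$.
\end{lemma}
\begin{proof}
Take $t$ bounded. We have $\phi_i/\phi_j\lesssim e^{-\kappa|i-j|}$ if
$i\ge j\ge0$ or $i\le j\le0$. Using $e_j=-\sum_{i<j}\phi_iv_i$ for $j\le0$, we
get the boundedness from Young's inequality. Next, $\cB v=0$ means that
$e_j/(\phi_{j-1}\phi_j)$ is independent of $j$, that is, $v$ is a multiple of
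$J\phi=\dot u_c$.

If $v$ solves \eqref{eq:lin}, the sum for $\dot e_j$ telescopes to
$\phi_{j-1}k_jv_j+\phi_jk_{j-1}v_{j-1}$. Together with $\dot\phi=kJ\phi$ and
$\phi_jv_j=e_j-e_{j+1}$, this gives for $\psi=\cB v$
\begin{equation}\label{eq:moutard}
\frac d{dt}\frac{e_j}{\phi_{j-1}}=k_jv_j+\tilde k_{j-1}\psi_{j-1},\qquad
\frac d{dt}\frac{e_{j+1}}{\phi_{j+1}}=k_jv_j+\tilde k_{j+1}\psi_{j+1}.
\end{equation}
Subtraction yields \eqref{eq:tlin}. The same computation with $v=0$ and
$e_j=-1$ shows that $\Xi_j=1/\phi_{j+1}-1/\phi_{j-1}$ solves \eqref{eq:tlin}.
Its profiles are odd, and positive for $x>0$. By oddness, the constants in the
analogue of \eqref{eq:trav} vanish for $\Xi$.

Since $\pd_cu_c-(t/c)\dot u_c$ is traveling with the even profiles
$\pd_cP,\pd_cR$, the solution $\Psi$ is traveling. From
$\sum_{i<j}\phi_i\pd_cu_{c,i}=E'-e_j$ and from Lemma \ref{lem:wave} (iv),
respectively, we obtain
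$$\Psi_j(-x)=\Psi_j(x)+E'\Xi_j(x),\qquad
\lim_{x\to\infty}e^{2\kappa x}\Psi_j(x)
=\frac{\varrho\,\kappa'(c)}{2\sinh\kappa}>0.$$
So the constants vanish for $\Psi$ as well. If $E'\ge0$, Lemma \ref{lem:sturm}
(ii) applies to $c^{-2}A\tilde k_0A\tilde k_1$, $\Xi_1$ and $\Psi_1$. It gives
$\Psi_1>0$, and then $\Psi_0>0$.
\end{proof}

\begin{lemma}\label{lem:real}
Let $E'(c)\ge0$, and let $\tilde M$ be the period map of \eqref{eq:tlin} on
$l^2_a$. Then every eigenvalue of $\tilde M$ with $|\zeta|>\rho_0$ lies in
$[0,1]$.
\end{lemma}
\begin{proof}
As $J$ is invertible on $l^2_a$, we may consider $\dot w=\tilde kJw$ instead.
For a large integer $L$, let $\vartheta_j=\max(1-(1+|j|)/L,0)$, and let $M_L$
be the period map of $\dot w=\vartheta\tilde kJw$. Divide $[0,1/c]$ into $n$
equal parts, and at each division point $t$ apply the letters
$G_j(\vartheta_j\tilde k_j(t)/(cn))$ with $\vartheta_j>0$. This defines words
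$X_n$ with $SX_n\to M_L$.

Attach to the letter $(j,t)$ the number $\Psi_j(t)>0$. The weighted sum of
these numbers over the letters linked to $(j,t)$ is, up to $o(1)$ as
$n\to\infty$,
$$\vartheta_{j-1}\int_0^t\tilde k_{j-1}\Psi_{j-1}\,dt'
+\vartheta_{j+1}\int_t^{1/c}\tilde k_{j+1}\Psi_{j+1}\,dt'
\le\Bigl(1-\frac1L\Bigr)\Psi_j(t).$$
Indeed, the two integrals add up to $c^{-1}A(\tilde k_{j+1}\Psi_{j+1})$ at
$x=j/2-ct$. Hence $X_n$ is subcritical for large $n$. By Lemma \ref{lem:word}
and a translation, the eigenvalues of $M_L$ on $\cW_L/\cW_{-L}$ lie in
$[0,1]$. An eigenvector of $M_L$ in $l^2_a$ with $|\zeta|>e^{-a}$ satisfies
$w_{j+2}=\zeta w_j$ for $j\ge L$, so it belongs to $\cW_L$. It does not belong
to $\cW_{-L}$, where $M_L=S$. Therefore $\zeta\in[0,1]$.

It remains to let $L\to\infty$. The symmetric part of $\vartheta J$ has norm
at most $2\sinh(a/2)+O(1/L)$, so $M_L^0=Se^{\vartheta J/c}$ has norm at most
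$\rho_0+O(1/L)$. The propagators and their adjoints converge strongly, and
$\tilde k-1$ is compact. By Duhamel's formula, the compact operators
$$F_L(\zeta)=(\zeta-M_L^0)^{-1}(M_L-M_L^0)$$
converge in norm to the corresponding operator $F(\zeta)$ without cutoff,
locally uniformly in $|\zeta|>\rho_0$. Let $\zeta_0\notin[0,1]$ and
$|\zeta_0|>\rho_0$. By the analytic Fredholm theorem, $1-F$ is invertible on a
small circle around $\zeta_0$. For large $L$, $(1-F_L)^{-1}$ is holomorphic
inside this circle and uniformly bounded on it. It is then uniformly bounded
at $\zeta_0$, so $1-F(\zeta_0)$ is injective and $\zeta_0$ is not an
eigenvalue.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
Let $E'\ge0$. The spectrum of $\hat M$ in $|\zeta|\ge1$ consists of
eigenvalues. Such an eigenvalue $\zeta\ne1$ would be an eigenvalue of $M$. Its
eigenvector $v$ would satisfy $\la\phi,v\ra=0$ by \eqref{eq:neutral}, and
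$\cB v\neq0$ would contradict Lemma \ref{lem:real}.

Suppose $\hat Mz=z$. If $\ell(z)=0$, then \eqref{eq:neutral} and the
description of $\ker(M-1)$ give $z\in\cN$, so $z=0$. By \eqref{eq:neutral} we
also have $\ell(z)E'=0$, which proves (i). Now let $E'=0$ and $z\in Z_0$. Then
$(\tilde M-1)\cB z=\ell(z)\Psi$. The traveling sequence
$\omega_j=\sum_{i\ge0}\Psi_{j-1-2i}$ is positive, belongs to $l^2_{-a}$ and
solves $\dot\omega=\tilde kJ\omega$. So it annihilates the range of
$\tilde M-1$. Since $\la\omega,\Psi\ra>0$, we get $\ell(z)=0$ and $z=0$. As
$\hat M$ preserves $\la\phi,\cdot\ra$, this proves (iii) except for the sign
of $\ell_*$.

For (ii) we use a parity argument, as Pego and Weinstein \cite{PW} did for
KdV. Let $K$ be as in Lemma \ref{lem:wave} (ii) and $\pd^{-1}=-\int_x^\infty$.
On $L^2_a$, consider the real operators
$$K_\mu=(1-\mu\pd^{-1})^{-2}K=(\pd-\mu)^{-2}\pd^2K,\qquad\mu\ge0.$$
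They are analytic in $\mu$ and tend to $0$ as $\mu\to\infty$. Modulo compact
operators, $K_\mu$ is the multiplier $\{2\sinh(s/2)/(cs-c\mu)\}^2$,
$\operatorname{Re}s=-a$. This omits $[1,\infty)$ because $2\sinh(a/2)<ca$. So
$K_\mu$ has finitely many eigenvalues in $(1,\infty)$. Their number, counted
with multiplicity, can change its parity only where $1$ is an eigenvalue.

Let $\nu(\mu)$ be the simple eigenvalue with $\nu(0)=1$. Since
$(1-K)\pd_cR=-2R/c$,
$$(1-K_\mu)(R'-\mu c\pd_cR)=\mu^2\pd^{-1}(R+2c\pd_cR)+O(\mu^3).$$
We pair this with the left eigenvector $V'(R)_x+O(\mu)$ and use \eqref{eq:dE}
to get
$$\nu(\mu)=1+\frac{cE'\mu^2}{\int V''(R)R'^2dx}+O(\mu^3).$$
If $E'<0$, the number above is $1$ for small $\mu>0$ and $0$ for large $\mu$.
Hence $K_\mu Y_1=Y_1$ for some $\mu>0$ and $Y_1\ne0$. With
$Y_0=c^{-1}(1-\mu\pd^{-1})^{-1}A(k_1Y_1)$, the sequence
$e^{c\mu t}Y_j(j/2-ct)$ solves \eqref{eq:lin}. It lies in $l^2_a$ because
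$Y_j,Y_j'\in L^2_a$. So $e^\mu$ is an eigenvalue of $M$ and of $\hat M$.

Finally, let $E'(c)=0$. For speeds $s$ near $c$, define $\hat M_s$ and
$\ell_s$ with the same space $Z$. Then $\hat M_s$ has a simple real eigenvalue
$\zeta_s$ near $1$, and its remaining spectrum lies in the open unit disc.
Normalize the eigenvector by $\la H'(U_s[0]),z_s\ra=1$. Then
\eqref{eq:neutral} gives $1-\zeta_s=\ell_s(z_s)E'(s)$. By (i) and (ii),
$\ell_s(z_s)>0$ whenever $E'(s)\ne0$. Letting $s\to c$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:4}
Theorems \ref{thm:1} and \ref{thm:2} involve $V$ only near the ranges of the
waves. So we may assume that $I=\R$ and that $V''$, $1/V''$, $V'''$ and
$V''''$ are bounded. Then solutions are global and bounded in $l^2$.

We first record the virial estimate of \cite{M1} in the form we need. Fix
$\sigma'>1$ smaller than $\sigma$ and than the speeds of the waves, and let
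$\psi(x)=(1+e^{-2bx})^{-1}$.

\begin{lemma}\label{lem:virial}
Let $b>0$ be small. Suppose $\dot w=J(H'(w)+F)$ and $\dot y\ge\sigma'$, and
let $\psi_j,\psi_j'$ be the values of $\psi,\psi'$ at $j/2-y(t)$. Then
$$\frac d{dt}\sum\psi_jh_j(w_j)\le-\theta\sum\psi_j'w_j^2
+C\sum\psi_j'|w_j|^3+C\sum\psi_j|w_j||(JF)_j|.$$
\end{lemma}
\begin{proof}
Apart from the term containing $F$, the derivative equals
$$\sum(\psi_{j+1}-\psi_j)h_j'(w_j)h_{j+1}'(w_{j+1})
-\dot y\sum\psi_j'h_j(w_j).$$
Since $|\psi''|\le2b\psi'$, the first sum is at most
$\frac12e^b\sum\psi_j'h_j'(w_j)^2$. Both $h_j'(r)^2$ and $2h_j(r)$ are
$r^2+O(|r|^3)$, so it suffices that $e^b<\sigma'$.
\end{proof}

We now follow one wave, of velocity $c>1$, while it passes the lattice points.
Fix $b\le\min(1,\kappa)/4$ as in Lemma \ref{lem:virial}, and use the notation
of Section \ref{sec:3} with $a=b/2$. For a large number $L$, put
$\chi_j=1-\psi(j/2-L)$. Let $u$ be a solution with $\|u\|_{l^2}\lesssim1$. An
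\emph{$n$-th frame} is a time $t_n$ and a speed $s_n$ such that
$$w_n=S^nu(t_n)-U_{s_n}[0]\quad\text{satisfies}\quad z_n:=\chi w_n\in Z.$$
The energy of the wave and the energy in front of it are measured by
$$\cE_n=E(s_n)+\la H'(U_{s_n}[0]),w_n\ra,\qquad
\cI_n=\sum_j(1-\chi_j)h_j(w_{n,j}).$$
In the next two lemmas, only constants written $C_L$ depend on $L$. We do not
require $w_n$ to be small far from the wave.

\begin{lemma}\label{lem:step}
Let $L$ be large, and let $\eta>0$ be small depending on $L$. Suppose that an
$n$-th frame satisfies, for some $d_n\le\infty$,
\begin{equation}\label{eq:small}
|s_n-c|+\|w_n\|_{l^2(|j|\le d_n)}+1/d_n\le\eta.
\end{equation}
Then $\|z_n\|_a\le C_L\eta$, and there are an $(n+1)$-th frame and $g_n\ge0$
such that
\begin{gather}
|t_{n+1}-t_n-1/s_n|+|s_{n+1}-s_n|+\|z_{n+1}\|_a
+|\cE_{n+1}-\cE_n|^{1/2}\lesssim\|z_n\|_a,\label{eq:s1}\\
\begin{split}
\|z_{n+1}-\hat Mz_n\|_a&+|s_{n+1}-s_n-\ell(z_n)|\\
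&+|\cE_n-E(s_n)-\la\phi,z_n\ra|\lesssim g_n,
\end{split}\label{eq:s2}\\
g_n^2\le Ce^{-bL}\|z_n\|_a^2+Ce^{bL}(\cI_n-\cI_{n+1})+C_Le^{-ad_n/2}.
\label{eq:s3}
\end{gather}
\end{lemma}
\begin{proof}
The weight $\chi_je^{aj/2}$ lies between $\frac12e^{-b|j|}$ and
$C_Le^{-a|j|/2}$, which gives the first claim. For $0\le t\le2$, put
$w(t)=S^nu(t_n+t)-u_{s_n}(t)$. Then $\dot w=Jqw$ with bounded coefficients
$q_j=k_j+O(\eta+|w_j|)$. The propagators of this equation and of
\eqref{eq:lin} have matrix entries $O(e^{-|i-j|})$. So they are bounded,
uniformly in $L$, in all the weighted norms below, and
$|w_j(t)|\lesssim\eta$ for $|j|\le d_n/2$. In particular,
\begin{equation}\label{eq:loc}
\sum e^{(b-3\kappa/4)|j|}w_j(t)^2\lesssim\|\chi w(t)\|_a^2\lesssim\|z_n\|_a^2.
\end{equation}
We will combine this with two facts. We have $1-\chi_j\le e^{-2bL}e^{bj}$, and
for bounded $y$ the entries of $U_s[y]$ and of its derivatives in $(s,y)$ up
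to order two are $O(e^{-3\kappa|j|/4})$.

We look for $t_{n+1}=t_n+1/s_n+\tau$ and $s_{n+1}$ such that
$$z_{n+1}=\chi\{u_{s_n}(\tau)-U_{s_{n+1}}[0]+Sw(1/s_n+\tau)\}\in Z.$$
The derivatives of this expression in $\tau$ and $s_{n+1}$ are within
$O(e^{-2bL}+C_L\eta)$ of $\dot u_c$ and $-\pd_cu_c$. By the implicit function
theorem, there is a solution with
$|\tau|+|s_{n+1}-s_n|+\|z_{n+1}\|_a\lesssim\|z_n\|_a$.

By $J^*=-J$, the terms linear in $w$ cancel in the derivative of
$\la H'(u_{s_n}(t)),w(t)\ra$, which is therefore $O(\|z_n\|_a^2)$ by
\eqref{eq:loc}. For fixed $u$, the gradient of
$H(U_s[y])+\la H'(U_s[y]),u-U_s[y]\ra$ in $(s,y)$ is
$\la\nabla H'(U_s[y]),u-U_s[y]\ra$. So the change of frame also contributes
$O(\|z_n\|_a^2)$ to $\cE_{n+1}-\cE_n$. This proves \eqref{eq:s1}.

By Duhamel's formula,
$$\|\chi Sw(1/s_n+\tau)-\chi Mw_n\|_a\le C_L\eta\|z_n\|_a+C_Le^{-ad_n/4}.$$
Put $f_n^2=\sum\psi'(j/2-L)w_{n,j}^2$. Since
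$$|\chi_i-\chi_j|\lesssim e^{2b|i-j|}\psi'(j/2-L),\qquad
e^{aj}\psi'(j/2-L)\lesssim e^{2aL},$$
we have $\|\chi Mw_n-Mz_n\|_a\lesssim e^{aL}f_n$. For small $\eta$ we obtain
\begin{gather*}
z_{n+1}+(s_{n+1}-s_n)\pd_cu_c-\tau\dot u_c=Mz_n+O(g_n),\\
g_n:=e^{-bL}\|z_n\|_a+e^{aL}f_n+C_Le^{-ad_n/4}.
\end{gather*}
The last term on the left of \eqref{eq:s2} is
$O((\eta+e^{-2bL})\|z_n\|_a)$ by \eqref{eq:loc}. Thus \eqref{eq:s2} holds.

Finally, apply Lemma \ref{lem:virial} to $w$ with $y(t)=L+t/(t_{n+1}-t_n)$ and
$|F_j|\lesssim|u_{s_n,j}w_j|$. The cubic term is absorbed for $|j|\le d_n/2$,
and the rest of it is at most $C_Le^{-ad_n/2}$. By \eqref{eq:loc}, the term
with $F$ and the change of frame contribute $O(e^{-2bL}\|z_n\|_a^2)$. Hence
$$\cI_{n+1}-\cI_n\le-\theta f_n^2+Ce^{-2bL}\|z_n\|_a^2+C_Le^{-ad_n/2}.$$
Since $2a=b$, this gives \eqref{eq:s3}.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $L$ be large and $\eta$ small. Suppose that frames are constructed by
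Lemma \ref{lem:step} for $0\le n<m$, where $m\ge1$, and put
$$\Sigma_m=\sum_{n\le m}\|z_n\|_a^2,\qquad
\Gamma_m=e^{bL}\max(\cI_0-\cI_m,0)+C_L\sum_{n<m}e^{-ad_n/2}.$$
If $E'(c)>0$, then $\Sigma_m\lesssim\|z_0\|_a^2+\Gamma_m$. If $E'(c)=0$, then
\begin{equation}\label{eq:lyap}
\Lambda_m+\theta\Sigma_m\le\Lambda_0+C(\|\bar z_0\|_a^2+\Gamma_m),
\end{equation}
where $\Lambda_n=\ell_*\int_c^{s_n}(E(s)-\cE_n)\,ds$ and
$\bar z_n=z_n-\la\phi,z_n\ra z_*$.
\end{lemma}
\begin{proof}
By \eqref{eq:s3}, $\sum_{n<m}g_n^2\lesssim e^{-bL}\Sigma_m+\Gamma_m$. If
$E'(c)>0$, then \eqref{eq:s2}, Proposition \ref{prop:lin} and Young's
inequality give $\Sigma_m\lesssim\|z_0\|_a^2+\sum_{n<m}g_n^2$, and the claim
follows for large $L$.

If $E'(c)=0$, the same argument gives
$\sum_{n\le m}\|\bar z_n\|_a^2\lesssim\|\bar z_0\|_a^2+\sum_{n<m}g_n^2$. By
\eqref{eq:s1} and \eqref{eq:s2},
\begin{align*}
\Lambda_{n+1}-\Lambda_n
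&\le-\ell_*(\cE_n-E(s_n))(s_{n+1}-s_n)+C_L\eta\|z_n\|_a^2\\
&\le-\tfrac12\ell_*^2\la\phi,z_n\ra^2+C(\|\bar z_n\|_a^2+g_n^2)
+C_L\eta\|z_n\|_a^2\\
&\le-\theta\|z_n\|_a^2+C(\|\bar z_n\|_a^2+g_n^2).
\end{align*}
Summing over $n<m$ and using $\Sigma_m\lesssim\Sigma_{m-1}$, we get
\eqref{eq:lyap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Fix $b$, $L$ and $\eta$, in this order, suitable for all $N$ waves. Constants
may now depend on them. We apply the construction above to each wave
separately, after a translation and the symmetries of Section \ref{sec:2}, and
mark the resulting quantities by a superscript $i$. On $-2\le t\le0$, the
solution is within $O(\delta)$ of $\sum U_{c_i}[y_i+c_it]$. So the implicit
function theorem gives initial frames with $t_0^i\in[-2,0]$ and
$|s_0^i-|c_i||+\|z_0^i\|_a\lesssim\delta$.

For $t_n^i\le t<t_{n+1}^i$, let $u^i(t)$ be the wave
$S^{-n}u_{s_n^i}(t-t_n^i)$, carried back to the original coordinates. For
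$t<t_0^i$ use the formula with $n=0$. Let $s^i(t)$ be its speed, and put
$$w=u-\sum_iu^i,\qquad \cE^i(t)=H(u^i)+\la H'(u^i),u-u^i\ra.$$
Suppose that for $t<T$ the construction is defined and
\begin{equation}\label{eq:boot}
\|w(t)\|_{l^2}+\sum_i\bigl|s^i(t)-|c_i|\bigr|\le\eta/2.
\end{equation}
The velocities $c_i$ are distinct, so by \eqref{eq:s1} the distances between
the waves are at least $\theta(1/\delta+t)$. Hence \eqref{eq:small} holds with
$d_n\ge\theta(1/\delta+n)$ whenever $t_n^i<T$, and the construction extends to
$t=T$. Let $\Sigma^i$ be the sum of $\|z_n^i\|_a^2$ over $t_n^i\le T$. The
proof of \eqref{eq:s1} shows that
\begin{equation}\label{eq:var}
|\cE^i(t)-\cE^i(0)|\lesssim\delta^2+\Sigma^i\quad\text{for $-2\le t\le T$}.
\end{equation}

Expand $h_j$ to second order in $w$. The terms which couple different waves,
or one wave with the cutoff of another, are $O(e^{-\theta/\delta})$. By
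convexity, we obtain
\begin{equation}\label{eq:convex}
\theta\|w\|_{l^2}^2-\delta^2\le H(u)-\sum_l\cE^l\le C\|w\|_{l^2}^2+\delta^2,
\end{equation}
and, if $c_i>0$ and $t=t_n^i$,
$$-\delta^2\le\cI_n^i-\sum_{l>i}\cE^l\le C\|w\|_{l^2}^2+\delta^2.$$
Together with \eqref{eq:var}, the latter gives
$\Gamma_m^i\lesssim\delta^2+\sum_{l>i}\Sigma^l$. If $c_i<0$, the same holds
with $l<i$.

If $E'>0$ for the $i$-th wave, then $\Sigma_m\lesssim\delta^2+\Gamma_m$ by
Lemma \ref{lem:sum}. If $E'=0$, then (E) implies $\ell_*>0$ and, with
$c=|c_i|$,
$$\Lambda_m\ge-\ell_*(\cE_m-E(c))(s_m-c)\ge-C\delta-C_L\eta\Sigma_m.$$
As $\eta$ was chosen small, \eqref{eq:lyap} gives
$\Sigma_m\lesssim\delta+\Gamma_m$. Starting from the outermost wave in each
direction and moving inwards, we conclude that $\Sigma^i\lesssim\delta$ for
all $i$. If $E'>0$ for all waves, then $\Sigma^i\lesssim\delta^2$.

By conservation of $H$, \eqref{eq:var}, \eqref{eq:convex} and \eqref{eq:loc},
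$$\|w(t)\|_{l^2}^2+\sum_i|E(s^i(t))-E(|c_i|)|^2
\lesssim\delta^2+\sum_i\Sigma^i\quad\text{for $t\le T$}.$$
In view of (E), the left hand side of \eqref{eq:boot} tends to $0$ with
$\delta$, uniformly for $t\le T$ and in $T$. It is $O(\delta)$ if $E'>0$ for
all waves. So \eqref{eq:boot} persists beyond $T$, and hence for all time.

Choose a $C^1$-function $x_i$ whose value and derivative at each $t_n^i$ are
the position and the velocity of $u^i$, and which is cubic in between. By
\eqref{eq:s1}, $x_i$ and $\dot x_i$ differ from that position and velocity by
$O(\|z_n^i\|_a)$ on $[t_n^i,t_{n+1}^i]$. This proves \eqref{eq:orb}. Since
$\sum_n\|z_n^i\|_a^2<\infty$, the sequence $\cE_n^i$ converges and
$\cE_n^i-E(s_n^i)\to0$. By (E), $s_n^i$ converges, so $\dot x_i$ has a limit
$c_i^+$.

Finally, apply Lemma \ref{lem:virial} to $w$, with
$y(t)=y_0+\sigma'(t-T_0)$ and
$|F|\lesssim\sum_i|u^iw|+\sum_{i\ne l}|u^iu^l|$. The cubic term is absorbed.
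Using \eqref{eq:loc} for the term with $F$ and for the jumps of $w$, we get
for $t\ge T_0$
$$\sum_j\psi_jh_j(w_j(t))\le\sum_j\psi(j/2-y_0)h_j(w_j(T_0))
+C\sum_{t^i_{n+1}\ge T_0}\|z_n^i\|_a^2+Ce^{-\theta T_0}.$$
The right hand side is as small as we like if first $T_0$ and then $y_0$ are
large. Since $\sigma t\ge y(t)$ for large $t$, we have
$\|w(t)\|_{l^2(j/2\ge\sigma t)}\to0$. Reflection gives the same for
$j/2\le-\sigma t$, and \eqref{eq:asym} follows.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:5}
\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $c>1$, and suppose that the wave is orbitally stable. We take
$u(0)=U_{s_0}[0]+z_0/\chi$, where $z_0\in Z$ has finite support; such
sequences are dense in $Z$. We use Lemma \ref{lem:step} with $t_0=0$ and
$d_n=\infty$.

If $s_0-c$ and $z_0$ are small, then \eqref{eq:small} holds for all $n$.
Indeed, $u$ stays within $\varepsilon\ll\eta$ of the orbit of the wave. If
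\eqref{eq:small} holds for $n$, then $S^{n+1}u(t_{n+1})$ is within
$\varepsilon$ of some $U_c[y]$, and $|y|+|s_{n+1}-c|\le C_L\eta$. The
condition $z_{n+1}\in Z$ now forces $|y|+|s_{n+1}-c|\lesssim\varepsilon$,
which gives \eqref{eq:small} for $n+1$.

Suppose $E'(c)<0$. Choose $\rho>1$ such that the circle $|\zeta|^2=\rho$
avoids the spectrum of $\hat M$ and leaves an eigenvalue outside. Taking the
difference of the squares of adapted norms on the two spectral subspaces, we
get a bounded quadratic form $Q$, positive at some finitely supported
$\tilde z\in Z$, with $Q(\hat Mz)\ge\rho Q(z)+\|z\|_a^2$. For large $L$,
\eqref{eq:s2} and \eqref{eq:s3} give
$$Q(z_{n+1})-Ce^{bL}\cI_{n+1}\ge\rho Q(z_n)-Ce^{bL}\cI_n
\ge\rho\{Q(z_n)-Ce^{bL}\cI_n\}.$$
Take $s_0=c$ and $z_0=\epsilon\tilde z$. Then
$\cI_0\le C(\tilde z)e^{-2bL}\epsilon^2$, so the expression in braces is
positive for $n=0$ if $L$ is large. Hence $Q(z_n)\to\infty$,which contradicts $\|z_n\|_a\le C_L\eta$.

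Suppose $E'(c)=0$. Choose $\tilde z$ close to $z_*$, and then $L$ large. Take
$s_0=c+\epsilon$ in the interval where $E$ is nonincreasing, with
$\epsilon\ne0$ small, and $z_0=\epsilon\tilde z/\ell_*$. Then
$\Lambda_0/\epsilon^2$ is close to $-1$, while $\|\bar z_0\|_a^2/\epsilon^2$
and $\Gamma_m/\epsilon^2\le e^{bL}\cI_0/\epsilon^2$ are small. By
\eqref{eq:lyap}, with a smaller $\theta$,
\begin{equation}\label{eq:neg}
\Lambda_n\le-\epsilon^2/2-\theta\Sigma_n\quad\text{for all $n\ge0$}.
\end{equation}
In particular $\Sigma_n$ is bounded and $z_n\to0$.

The speed $s_n$ cannot cross $c$. For if $(s_n-c)(s_{n+1}-c)\le0$, both
factors are $O(\|z_n\|_a)$, and
$$\Lambda_i=-\ell_*(\cE_n-E(s_n))(s_i-c)+O(\|z_n\|_a^3)
\quad\text{for $i=n,n+1$}.$$
One of the two leading terms is nonnegative, contrary to \eqref{eq:neg}. Thus
$E$ is nonincreasing between $c$ and $s_n$. Since $\ell_*>0$ unless $E$ is
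constant, we have $\ell_*\int_c^{s_n}(E(s)-E(s_n))\,ds\ge0$. So
$\Lambda_n\ge-C\|z_n\|_a\to0$, which again contradicts \eqref{eq:neg}.
\end{proof}

\section{Proof of Theorem \ref{thm:3}}\label{sec:6}
Let $c>1$, $R>0$ and $r_0=R(0)$. For a $C^1$-function $f$ with $f(0)=0$, put
$$\la f\ra=\int f(u_{c,1}(t))\,dt=\frac1c\int f(R(x))\,dx,$$
and let $\la f\ra'$ be its derivative along the branch, with $f$ fixed.

\begin{lemma}\label{lem:moment}
Suppose {\rm(V)} and $E'(c)=0$. Let $m$ be $C^1$ near $[0,r_0]$, with $m(r)/r$
strictly decreasing on $(0,r_0]$. Then $\la V'm\ra'<0$.
\end{lemma}
\begin{proof}
Let $v=\pd_cu_c$, let $e_j$ and $\Psi$ be as in Section \ref{sec:3}, and
evaluate $m$ and $m'$ at $u_{c,1}$. Since $E'=0$, we have $e_1/\phi_0\to0$ as
$t\to\pm\infty$. By \eqref{eq:moutard}, $\dot u_{c,1}=\phi_0-\phi_2$ and an
integration by parts,
$$\la V'm\ra'=\int\{k_1v_1m+(e_1-e_2)m'\}\,dt
=\int\{\phi_2\Psi_1m'-\tilde k_0\Psi_0m\}\,dt.$$
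As $c\Psi_1=A(\tilde k_0\Psi_0)$, this equals
$-c^{-2}\int\tilde k_0\Psi_0\tau\,dx$, where
$$\tau(x)=c\,m(R(x+\tfrac12))-\int_{x-1/2}^{x+1/2}m'(R(y))P(y+\tfrac12)\,dy.$$
By Lemma \ref{lem:moutard}, it suffices to show $\tau>0$. The derivative
$\tau'(x)=P(x)\{m'(R(x-\frac12))-m'(R(x+\frac12))\}$ is odd, so we may assume
$x\ge0$. Put $r=R(x+\frac12)$. Inside the interval of integration $R(y)>r$,
and therefore $m'(R(y))\le m(R(y))/R(y)<m(r)/r$. The integral of
$P(y+\frac12)$ over this interval is $cr$. Hence $\tau(x)>0$.
\end{proof}

\begin{lemma}\label{lem:amp}
Under {\rm(V)}, we have $2V(r_0)\le c^2r_0^2$.
\end{lemma}
\begin{proof}
Put $F=V'(R)$. Then
$$c^2V(R(x))=\iint_{y<x<z<y+1}F(y)F(z)\,dy\,dz,$$
because both sides vanish at infinity and have the same derivative by
\eqref{eq:wave}. Let $(s,t)$ be uniformly distributed on the triangle $s,t>0$,
$s+t<1$. Since $F$ is even, $2c^2V(r_0)$ is the mean of $F(s)F(t)$, while
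$c^2r_0=A^2F(0)$ is the mean of $F(s)$ and of $F(t)$. The function $F(s)$
decreases in $s$, and the conditional mean $(1-s)^{-1}\int_0^{1-s}F$ of $F(t)$
increases. Chebyshev's integral inequality gives $2c^2V(r_0)\le(c^2r_0)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
(i) Replacing $u$ by $\alpha u$, we may assume $\alpha=1$ and
$0\le\beta\le2/3$. Put $\mu=\int R\,dx$. We first show that
\begin{equation}\label{eq:shape}
E/\mu\ge V(r_0)/r_0.
\end{equation}
Let
$$f(r)=\frac{V'}r=1+r+\beta r^2,\qquad
g(r)=\frac{V'}2+\frac Vr=r+\frac56r^2+\frac34\beta r^3.$$
By \eqref{eq:wave}, the means of $f(R)$ and $g(R)$ for the probability measure
$R\,dx/\mu$ are $c^2$ and $E/\mu$. Moreover, $g$ is a convex function of $f$,
because
$$g''f'-g'f''=\tfrac53-2\beta+\tfrac92\beta r+\tfrac92\beta^2r^2>0.$$
Define $r_1>0$ by $f(r_1)=c^2$. By Lemma \ref{lem:amp},
$c^2\ge1+\frac23r_0+\frac12\beta r_0^2\ge f(\frac23r_0)$, so
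$r_1\ge\frac23r_0$. Now Jensen's inequality gives
$$E/\mu\ge g(r_1)\ge\tfrac34c^2r_1\ge\tfrac12c^2r_0\ge V(r_0)/r_0.$$

Next we show that $E'(c)\ne0$. Assume the contrary. By \eqref{eq:dE},
$\la rV'\ra'=0$. Since $E/c=\frac12\la rV'\ra+\la V\ra$, we get
$\la V\ra'=-E/c^2$. Differentiating $\la V'\ra=c^2\la r\ra$, we get
$\la r\ra'-c^{-2}\la V'\ra'=-2\mu/c^2$. Hence $\la V'm\ra'=0$ for
$$m(r)=\frac{r-2\mu V(r)/E}{V'(r)}-\frac1{c^2}.$$
On the other hand, put $\gamma=2VV''/V'^2$, $\omega=2V/(rV')$ and
$s=\mu V/(Er)$. Then $r\omega'=2-\omega-\gamma$, and consequently
$$-2V\Bigl(\frac mr\Bigr)'=\Bigl(1-\frac{2V}{c^2r^2}\Bigr)
+(1-s)(\gamma-1)+s(3-\gamma-2\omega).$$
For $0<r<r_0$, the first term is positive by Lemma \ref{lem:amp}, and
$0\le s\le1$ by \eqref{eq:shape}. Furthermore,
\begin{align*}
V'^2(\gamma-1)&=\tfrac23r^3+(\tfrac13+\tfrac32\beta)r^4+\beta r^5
+\tfrac12\beta^2r^6\ge0,\\
V'^2(3-\gamma-2\omega)&=(\tfrac13-\tfrac12\beta)r^4+\tfrac23\beta r^5
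+\tfrac12\beta^2r^6\ge0.
\end{align*}
So $m/r$ is strictly decreasing, which contradicts Lemma \ref{lem:moment}.

Finally, suppose $E'(c)<0$, and continue the branch to a maximal interval
$[c,\bar c)$. Since $E'$ never vanishes, $E$ decreases on it. So the norms
$\|R\|_{L^2}$ are bounded, and so are the amplitudes, because $V(r_0)\le E$.
By \eqref{eq:wave}, the square of the speed is at most $f(r_0)$. Thus
$\bar c<\infty$, and $r_0$ is bounded away from $0$. The profiles are
equicontinuous by \eqref{eq:wave}, and $2|x|R(x)^2\le\|R\|_{L^2}^2$. Hence
they converge uniformly, along a sequence of speeds tending to $\bar c$, to a
solitary wave of speed $\bar c$. Lemma \ref{lem:wave} (iii) extends the branch
beyond $\bar c$, a contradiction. Therefore $E'(c)>0$.

(ii) We have $c^2W=AV'(AW)$. With $\mathcal L=c^2-AV''(R)A$, this gives
$\mathcal L\pd_cW=-2cW$. By minimality, the form $\mathcal L$ is nonnegative
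on $W^\perp\subset L^2$. Suppose $\int W\pd_cW\,dx<0$. Then $\mathcal L$ is
positive on $\pd_cW$, and $L^2=W^\perp\oplus\R\pd_cW$ is an
$\mathcal L$-orthogonal decomposition. So $\mathcal L\ge0$, whereas it has the
eigenvalue $c^2(1-\nu_1)<0$ by Lemma \ref{lem:wave} (ii). Hence
$\int V'(R)\pd_cR\,dx=c^2\int W\pd_cW\,dx\ge0$, and \eqref{eq:dE} gives
$cE'\ge\int RV'(R)\,dx>0$.
\end{proof}

\end{document}
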